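\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[a4paper,margin=20mm]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Start}{\mathsf{Start}}
\newcommand{\Ask}{\mathsf{Ask}}
\newcommand{\Search}{\mathsf{Search}}
\newcommand{\Chk}{\mathsf{Check}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{df}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\title{On the failure of sharpness for bootstrap percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a bootstrap percolation rule on $\Z^2$ whose phase transition is not sharp. For every initial density in a nondegenerate interval the whole plane is almost surely infected, and yet with probability at least $cn^{-3}$ the infections within distance~$n$ of the origin do not suffice to infect it. This disproves Hartarsky's conjecture that $q_c=\tilde q_c$ for all two-dimensional update families. It also gives a planar kinetically constrained model which is ergodic, but has no spectral gap, on an interval of densities. The rule comes from a hierarchy of two-player games, each of which simulates the next one along thin crosses centred at rare patterns of the initial configuration.
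\\[.3cm]\textbf{Keywords:} bootstrap percolation, sharp phase transition, kinetically constrained models, self-simulation.
\\[.3cm]\textbf{MSC2020 subject classifications: 60K35, 82B43, 68Q80}
\end{abstract}

\section{Introduction and main results}
\label{s_intro}
Bootstrap percolation goes back to~\cite{CLR}; we work with its general form from~\cite{BSU}. An \emph{update family} is a finite collection~$\cU$ of finite nonempty subsets of $\Z^2\setminus\{0\}$. Given a set $A_0=A$ of \emph{infected} sites, one puts
\[
A_{t+1}=A_t\cup\{x\in\Z^2: x+U\subset A_t\text{ for some }U\in\cU\},\qquad [A]=\bigcup_{t\ge0}A_t .
\]
Under $\IP_q$ the sites belong to~$A$ independently with probability~$q$. Let $\Lambda_n=\{-n,\dots,n\}^2$ and
\[
\theta_n(q)=\IP_q\big[0\notin[A\cap\Lambda_n]\big].
\]
There are two natural critical values,
\[
q_c=\inf\{q:\IP_q[[A]=\Z^2]=1\}\qquad\text{and}\qquad
\tilde q_c=\inf\Big\{q:\sum_n n\theta_n(q)<\infty\Big\},
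\]
and clearly $q_c\le\tilde q_c$. The families with $q_c>0$, called subcritical, were characterized in~\cite{BSU,BBPS}; oriented site percolation is the simplest nontrivial one.

Hartarsky~\cite[Theorem~3.5]{H21} proved that $\theta_n(q)$ decays exponentially in~$n$ for every $q>\tilde q_c$. He conjectured~\cite[Conjecture~8.1]{H21} that
\begin{equation}
\label{eq_conj}
q_c=\tilde q_c\quad\text{for every update family on }\Z^2,
\end{equation}
extending a question of Schonmann~\cite{Sch} on nearest-neighbour rules. This would be the counterpart of the sharpness theorem of Menshikov~\cite{Men} and Aizenman and Barsky~\cite{AB} for percolation. The equality is known for all families which are not subcritical~\cite{H21} and for the spiral model~\cite{TB}. The closest earlier result is that of~\cite{H22}, where the method of~\cite{DRT} is used to prove it for every family whose rules lie in a common open half-space. We show that~\eqref{eq_conj} is false in general.

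\begin{theo}
\label{t_main}
There exist an update family on $\Z^2$ and numbers $0<q_1<q_2<1$ and $c>0$ such that, for every $q\in[q_1,q_2]$,
\begin{itemize}
\item[(a)] $\IP_q[[A]=\Z^2]=1$;
\item[(b)] $\theta_n(q)\ge cn^{-3}$ for all $n\ge1$.
\end{itemize}
In particular, $q_c\le q_1<q_2\le\tilde q_c$.
\end{theo}

In the \emph{kinetically constrained model} associated with~$\cU$, each site~$x$ is resampled at rate~$1$ from its marginal under~$\IP_q$, provided that $x+U$ is infected for some $U\in\cU$. For $q>q_c$ this process is ergodic, in the sense that $0$ is a simple eigenvalue of its generator on $L^2(\IP_q)$, see~\cite{CMRT}. For $q<\tilde q_c$ its spectral gap vanishes, and the infection time of the origin has infinite mean both in the stationary process and in bootstrap percolation~\cite[Theorems~3.5 and~3.7]{H21}. This gives the following.

\begin{cor}
For the family of Theorem~\ref{t_main} and every $q\in(q_1,q_2)$, the bootstrap infection time of the origin is almost surely finite and has infinite mean, and the kinetically constrained model is ergodic and has zero spectral gap.
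\end{cor}

\begin{remark}
Running the rule in parallel planes gives a non-sharp family on $\Z^d$ for each $d\ge2$. There is none on~$\Z$. Indeed, if some rule lies on one side of the origin, then a long infected interval infects a half-line and $\tilde q_c=0$; otherwise a long healthy interval is never infected and $q_c=1$. Our family has a very large range, and the theorem says nothing about nearest-neighbour rules.
\end{remark}

Here is the idea. A site stays healthy when one player of a certain game can keep a token on initially healthy sites for ever. The token has finite memory, but its position relative to a rare pattern of healthy sites, called a \emph{source}, stores further bits. In this way a game of level~$k$ simulates a game of level~$k+1$, played on the sources of order~$k+1$. The opponent can force the token up this hierarchy, and the passage to level~$k+1$ is allowed only inside a thin cross centred at a source of that order. A typical point misses these crosses at some level, which gives~(a). A source of order~$K$, however, is the centre of a cross at every level up to~$K$, and has only polynomially small probability, which gives~(b). To prove that it is in a cross, the token must be able to walk back to the centre; this is why the rules do not fit in a half-plane.

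Self-simulation, and the treatment of errors which are sparse at every scale, are ideas of G\'acs~\cite{Gacs}. We use the recursion theorem with growing scale ratios as in Durand, Romashchenko and Shen~\cite{DRS}, and we verify computations by the game of Chandra, Kozen and Stockmeyer~\cite{CKS}. In contrast with~\cite{Gacs,DRS}, our rule has to be monotone, and its hierarchy has to be found in an i.i.d.\ configuration.

The construction has three parameters, fixed in this order: $\alpha$, a sufficiently small rational $\delta>0$, and a sufficiently large integer~$\ell_0$. Constants~$C$ and implied constants may depend on $\alpha$ and~$\delta$, but not on~$\ell_0$ or on the level; $o(1)$ refers to $\ell_0\to\infty$, uniformly in the level.

Section~\ref{s_prelim} introduces the scales and a geometric lemma. The update family is defined in Section~\ref{s_games}, and the probability estimates are collected in Section~\ref{s_est}. The two parts of Theorem~\ref{t_main} are proved in Sections~\ref{s_a} and~\ref{s_b}.

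\section{Preliminaries: supported sets, scales and a dodging lemma}
\label{s_prelim}
Call a site \emph{open} if it is not in~$A$, and a set open if all its sites are. Suppose we are given a relation ``$x$ is supported by~$X$'', for $x\in X\subset\Z^2$, which is translation invariant, increasing in~$X$, determined by $X\cap(x+\Lambda_r)$ for some~$r$, and true for $X=\Z^2$. Let $\cU$ consist of the sets $U\subset\Lambda_r\setminus\{0\}$ such that $0$ is not supported by $\Z^2\setminus U$. A step of the process infects exactly those healthy sites which are not supported by the healthy set. Therefore:
\begin{itemize}
\item[(O)] $\Z^2\setminus[A]$ is the largest open set which supports each of its elements.
\end{itemize}

\subsection{Scales}
Fix an integer~$s$ for which the root $\lambda=1+\alpha>1$ of $\lambda^{s+1}=\lambda^s+1$ satisfies $\alpha\le1/100$, and put $\ell_k=\lambda^k\ell_0$. The probability $p=1-q$ of being open will always satisfy
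\[
p_0\le p\le2p_0,\qquad p_0=e^{-\delta\ell_0/2};
\]
thus $q_1=1-2p_0$ and $q_2=1-p_0$. We write $\IP$ for $\IP_q$.

Define integer vectors $e_0=(L,0)$, $e_0'=(0,L)$ and
\[
e_{k+1}=Q_k(5e_k+4e_k'),\qquad e_{k+1}'=Q_k(4e_k+5e_k'),
\]
with positive integers $L,Q_k$ such that $e^{\ell_k}\le\det(e_k,e_k')\le2e^{\ell_k}$. We choose them by any rule computable in time polynomial in~$\ell_k$. Note that $\ln Q_k=\alpha\ell_k/2+O(1)$.

The \emph{$k$-coordinates} of a vector~$x$ are its coordinates in the basis $(e_k,e_k')$, and $|x|_k$ is the larger of their absolute values. We speak of $k$-distance, and write $B_k(y,r)$ for the set of lattice points within $k$-distance~$r$ of~$y$. We have
\[
Q_k|x|_{k+1}\le|x|_k\le9Q_k|x|_{k+1}.
\]
Since $9^k\le\ell_k^C$, the unit ball of $|\cdot|_k$ lies between two discs of radii $e^{(1/2+o(1))\ell_k}$. So in all the parallelograms used below the number of lattice points is comparable to the area. Put
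\[
f_k=\lceil\ell_k^3\rceil,\quad R_k=f_k^5,\quad N_k=R_k^3,\quad m_k=2^{\lceil6\delta\ell_{k+1}\rceil},\quad h_k=\lfloor\tfrac14\log_2Q_k\rfloor .
\]
Thus $f_k,R_k,N_k$ are polynomial in~$\ell_k$, while $m_k$ is a small power of~$Q_k$. \emph{When working at level~$k$ we omit the index of $f,R,N,m,h,Q$, and distances and coordinates are those of level~$k$ unless another level is named.}

Sources have \emph{orders} $j\ge1$. Let $J$ be the least integer with $\lambda^J\ge\ell_0$. The \emph{level of assembly} of order~$j$ is $g(j)=-1$ for $j\le J$, and $g(j)=i$ for $j\in\{J+2i+1,J+2i+2\}$, $i\ge0$. In the latter case a source will consist of two or three \emph{parts}, indexed by $0\le t\le j-J-2i$. Part~$t$ has order~$j_t$ and is shifted by~$tw_i$, where
\[
j_0=J+2i,\qquad j_t=J+2i+t-1-s\quad(t\ge1),\qquad w_i=N_i^3(5e_i+4e_i').
\]
From $\ell_{j+1}=\ell_j+\ell_{j-s}$ and the choice of~$J$ we get
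\begin{equation}
\label{eq_orders}
\sum_t\ell_{j_t}=\ell_j,\qquad g(j_t)<i<j_t,\qquad \ell_i^2\le\ell_j\le2\ell_i^2,\qquad \ell_{j_t}\ge\lambda^{-s}\ell_i^2 .
\end{equation}
For $j\le J$ we have $\ell_j\le2\ell_0^2$.

\subsection{Dodging sparse obstacles}
Fix a level. A lattice point~$u$ is \emph{crowded} by a set $F\subset\Z^2$ if $F\cap B_k(u,N^4)$ contains $f+1$ points at mutual distances greater than~$500$. If $u$ is not crowded, then $F\cap B_k(u,N^4)$ is covered by at most~$f$ balls of radius~$500$ centred in~$F$.

For a vector $v$ with coordinates $(v^1,v^2)$ and an integer $0\le b<f^4$, let $v_b=v+bR^{-1}(-v^2,v^1)$. A \emph{$b$-path} is a sequence of lattice points with $|u_{i+1}-u_i-v_b|_k\le1/R$ for all~$i$.

\begin{lem}
\label{l_dodge}
Let $r\in\{1,R\}$, $\frac14\le|v|_k\le6$ and $N\le t\le100N$. Assume that $u$ is not crowded by~$F$ and is at distance at least~$rR$ from~$F$. Then, for all but $O(f)$ values of~$b$, every $b$-path of $t$ steps from~$u$ stays at distance at least~$r$ from~$F$ and ends at distance at least~$R^2$ from~$F$.
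\end{lem}
\begin{proof}
Let $o$ be the centre of a covering ball; it suffices to show that this ball excludes $O(1)$ values of~$b$. If a $b$-path is within distance~$r$ of the ball after $i$ steps, then
\[
|iv_b-(o-u)|_k\le i/R+r+500 .
\]
As $|o-u|_k\ge rR$, the angle between $v_b$ and $o-u$, measured in $k$-coordinates, is $O(1/R)$. The directions of consecutive vectors~$v_b$ differ by an angle of order~$1/R$, so this happens for $O(1)$ values of~$b$. If the path ends within distance~$R^2$ of the ball, then $|v_b-(o-u)/t|_k=O(1/R)$, which again holds for $O(1)$ values of~$b$.
\end{proof}

\section{The games and the update family}
\label{s_games}
For each $k\ge0$ we define a game between Prover (she) and Refuter (he). These games do not depend on the random configuration.

A \emph{position} of level~$k$ is a pair $(u,\sigma)$, where $u\in\Z^2$ is the location of a token. The \emph{state}~$\sigma$ consists of a \emph{control word} of $O(\ln\ell_k)$ bits and a \emph{tape} of $8h$ bits. The control word tells which of three kinds the state is.
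\begin{itemize}
\item In a \emph{Refuter's state} he writes one bit into a fixed place of the control word, and the turn passes to Prover.
\item In a \emph{Prover's state} she moves to a position $(u',\sigma')$ allowed by a relation $E_k(\sigma,\sigma',u'-u)$. At most one tape bit changes, and $|u'-u|_k\le2$. A move with $u'\ne u$ is called a \emph{step}.
\item A \emph{question} $\Ask(j,d,\rho)$ is a terminal state. Here $g(j)<k<j$, $1\le d\le4\ell_k$ and $\rho\in(\Z/d\Z)^2$ are written in the control word. Its intended meaning is that some source~$z$ of order~$j$ near~$u$ satisfies $z-u\equiv\rho\pmod d$.
\end{itemize}
Prover \emph{wins} in a state whose only move is to itself, and \emph{loses} in a state of hers which has no move. We describe the game through routines. Longer choices are made bit by bit; an invalid choice of Prover loses, and an invalid choice of Refuter is replaced by a valid one. Bookkeeping is done by forced moves of Prover, as on a Turing machine.

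\subsection{The routines}
\paragraph{Leap.} Prover chooses a vector~$v$ with coordinates in $R^{-1}\Z$ and $\frac14\le|v|_k\le1$. The integers $0\le b<f^4$ are split into $f^2$ groups of size~$f^2$. Prover chooses a group, Refuter chooses~$b$ in it, and Prover makes $N$ steps along a $b$-path. The token ends within distance $2N/f$ of $u+Nv$.

The token may \emph{carry} a residue modulo some $M\le4\ell_km$, thought of as $z-u$ for a fixed point~$z$. Before each step Prover writes down the displacement modulo~$M$. The step must agree with it, and it is then subtracted from the carried residue. The residue of $z-u$ modulo~$m$ is called the \emph{colour} of~$z$.

\paragraph{Assertion.} Prover may be required to \emph{assert} a statement about the current data and at most two unknown points~$z$, which enter through the vectors $z-u$. An unknown is either \emph{coloured}, in which case its colour is on the tape and its \emph{moduli} are the numbers $md$ with $1\le d\le4\ell_k$, or \emph{plain}, with moduli $1\le d\le4\ell_k$. Since $\mathrm{lcm}(1,\dots,n)\ge2^n$ for $n\ge7$ (see~\cite{Nair}), the residues for these moduli determine any vector of Euclidean length at most~$e^{\ell_k}$. This covers all the vectors $z-u$ that will occur. The statement is decided by a computation of a fixed universal Turing machine, of length polynomial in~$\ell_k$, whose input consists of a program, the parameters, the current data and these residues.

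Refuter may accept the assertion, and then the play continues. If he \emph{challenges} it, the current routine is abandoned, and he chooses one of two options.
\begin{itemize}
\item[(i)] He names an unknown and one of its moduli, and Prover names a residue.
\item[(ii)] Prover claims that the last row of the space-time table of the computation shows acceptance in a designated cell. Repeatedly, she names contents of the three cells from which the current cell is computed, consistently with her claim, and he selects one of them as her new claim. This leads to a claim about an input cell. If that cell belongs to a residue, she names the whole residue, consistently with the claim. Otherwise the claim is checked directly, and she wins or loses.
\end{itemize}
A residue named for a coloured unknown must reduce to its colour. A named residue is then \emph{audited}. For a coloured unknown, the audit of $\rho$ modulo~$md$ is $\Search(k+1,md,\rho)$ with budget $\lceil100Q/N\rceil$. Plain unknowns occur only in the routine $\Chk$.

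\paragraph{Search and Check.} In $\Search(j,M,\rho)$, where $g(j)\le k<j$, Prover carries $\rho$ through as many leaps as she likes within the given budget. Then $\Chk(j,M,\cdot)$ is run with the updated residue.

In $\Chk(j,M,\rho)$ the statement $z-u\equiv\rho\pmod M$, about a plain unknown~$z$, is challenged. A residue~$\rho'$ modulo~$d$ is audited as follows.
\begin{itemize}
\item If $g(j)<k$, the play goes to $\Ask(j,d,\rho')$.
\item If $g(j)=k$, Refuter chooses a part~$t$. Prover carries $\rho'+tw_k$ through exactly $8tN^2$ leaps, each with $|v-(\frac58,\frac48)|_k\le\frac1{100}$. The play then goes to $\Ask(j_t,d,\cdot)$ with the updated residue. This question is asked within distance $N^3/5$ of $u+tw_k$.
\end{itemize}

\paragraph{Simulation.} For $z\in\Z^2$ and $0\le I<2^h$, the $I$-th \emph{home} of~$z$ is $z+1000NI(e_k+e_k')$. The lines through it parallel to $e_{k+1}$ and $e_{k+1}'$ are the $I$-th \emph{row} and \emph{column} of~$z$. Distinct rows of~$z$ are more than $100N$ apart, and so are distinct columns. All homes are at $(k+1)$-distance $o(Q^{-1/2})$ from~$z$.

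Let $(z,\tau)$ be a position of level $k+1$, and let $I$ be the number written in the first~$h$ tape bits of~$\tau$. A position $(u,\sigma)$ at the beginning of the present routine \emph{represents} $(z,\tau)$ if $u$ is within distance~$2N$ of the $I$-th home of~$z$, and the tape of~$\sigma$ holds the colour of~$z$ and all of~$\tau$ except~$I$. The number~$I$ is thus recorded only by the location of the token. Below, $z$ and $z'$ are coloured unknowns.
\begin{itemize}
\item[(S1)] If $\tau$ is Refuter's, he chooses the bit, the stored control word is updated, and the routine restarts.
\item[(S2)] If $\tau$ is $\Ask(j,d,\rho)$, Prover writes a residue~$\rho'$ and asserts that $z-u\equiv\rho'\pmod d$. The play goes to $\Search(j,d,\rho+\rho')$ with budget $N_{k+1}Q$.
\item[(S3)] If $\tau$ is Prover's, she first makes a \emph{trip along a row of~$z$}. That is, she names one of the four signed coordinates, and makes any number of leaps whose vectors~$v$ have that signed coordinate at least~$\frac14$. After each leap she asserts that $u$ is within distance~$2N$ of a row of~$z$ and that $|u-z|_{k+1}\le5$.

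Next she writes the colour of~$z'$, a new control word of level $k+1$, and the place of the stored tape bit to be changed, if any. She asserts that $u$ is within distance~$2N$ of some row~$I$ of~$z$ and of some column~$I'$ of~$z'$, and that $E_{k+1}(\tau,\tau',z'-z)$ holds. Here $\tau$ is made of~$I$ and the old data, and $\tau'$ of~$I'$ and the new data.

Finally she updates the stored data, erases the colour of~$z$, makes a trip along a column of~$z'$ (defined in the same way), and asserts that $u$ is within distance~$2N$ of a home of~$z'$. The routine restarts.
\end{itemize}

\paragraph{Start.} The state $\Start$ has a tape of zeros. Prover writes the colour of a point~$z$ and asserts the \emph{ticket}:
\begin{equation}
\label{eq_ticket}
|u-z|_{k+1}\le10,\text{ and some $(k+1)$-coordinate of $u-z$ has absolute value at most }Q^{-1/2}.
\end{equation}
She then makes at most $N_{k+1}Q$ leaps, writes the colour of a new point~$z$, and asserts that $|u-z|_k\le2N$. The simulation begins, with $\tau$ the state $\Start$ of level $k+1$.

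\begin{lem}
\label{l_exist}
There is a sequence of games with the stated sizes of control words and tapes which satisfies the above description.
\end{lem}
\begin{proof}
The tape never holds more than one long item. This is either the stored part of a tape of level $k+1$, with $8h_{k+1}-h\le7.1h$ bits, or a counter of leaps, with at most $4.1h$ bits. Long items are only initialized, read, erased, decremented or changed in one bit, all of which can be done in place. The remaining data and work space take $O(\ln m)$ bits with an absolute implied constant, which is less than $0.9h$ when $\delta$ is small. Indices of table cells, the data of a leap and the data of a question have $O(\ln\ell_k)$ bits.

It remains to deal with the reference to $E_{k+1}$ in~(S3). Given a program~$\Pi$ and an exponent~$\kappa$, our description yields a program~$\Pi'$ which computes $E_k$ from $k$, $\ell_0$ and the arguments, when the tables have side $\lceil\ell_k^\kappa\rceil$ and use~$\Pi$ for~$E_{k+1}$. The program~$\Pi'$ never runs~$\Pi$: it only reads its text and applies the transition rule of the universal machine. Hence, for large~$\ell_0$, it runs in time $\ell_k^{\kappa_0}$, with $\kappa_0$ independent of $\Pi$ and~$\kappa$. Choose $\kappa$ so large that the tables accommodate all our statements whenever $\Pi$ runs in time $\ell_{k+1}^{\kappa_0}$. By Kleene's recursion theorem there is a program~$\Pi$ which prints its own text and then runs the corresponding~$\Pi'$. It defines the required games.
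\end{proof}

\subsection{The update family}
Choose greedily integers $0=c_1<c_2<\cdots$ with $c_n\le n^3$ whose positive differences are all distinct, and regard them as points of the horizontal axis. For $1\le j\le J$, let $V_j$ consist of the first $n_j=\lceil2(1-2\delta)\lambda^j/\delta\rceil$ of them. To the states~$\sigma$ of level~$0$ assign disjoint consecutive blocks $V_\sigma$ of $n_*=\lceil3/(2\delta)\rceil$ points each, following~$V_J$.

The sets $u+V_j$ and $u+V_\sigma$ are the \emph{source markers} and \emph{state markers} based at~$u$. A state marker shares at most one site with any other marker. There are at most $e^{2\alpha\ell_0}$ states of level~$0$, so each marker lies within Euclidean distance $e^{7\alpha\ell_0}$, hence within $0$-distance $o(1)$, of its base.

Given $X\subset\Z^2$, say that Prover \emph{holds} the position $(u,\sigma)$ of level~$0$ if she can ensure that one of the following happens:
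\begin{itemize}
\item the play goes on for ever without a step;
\item the first step leads to a position $(u',\sigma')$ with $u'+V_{\sigma'}\subset X$;
\item before any step the play reaches $\Ask(j,d,\rho)$, and there is $z\in B_0(u,3N_0^2)$ with $z-u\equiv\rho\pmod d$ and $z+V_j\subset X$.
\end{itemize}

\begin{df}
\label{d_rule}
A marker based at~$u$ is \emph{justified} by~$X$ if
\begin{itemize}
\item[(J1)] it is contained in~$X$;
\item[(J2)] $u'+V_{\Start}\subset X$ for some $u'$ such that both $0$-coordinates of $u'-u$ lie in $[1,N_0^2]$;
\item[(J3)] in the case of a state marker $u+V_\sigma$, Prover holds $(u,\sigma)$.
\end{itemize}
A site is \emph{supported} by~$X$ if it belongs to a marker justified by~$X$.
\end{df}

This relation is local, increasing and translation invariant, and it is true for $X=\Z^2$ because of the source markers. The family of Theorem~\ref{t_main} is the one associated with it in~(O).

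\section{Sources, faults and holes}
\label{s_est}
We define two versions of the sources. The set $S_j$ contains every point which Prover might pass off as a source, and the smaller set $T_j$ contains points on which she can rely.

\subsection{Apparent sources and faults}
The following definitions are made by induction on the level. For $j\le J$, let $S_j$ be the set of~$z$ such that $z+V_j$ is open. A lattice point~$y$ is a \emph{$0$-fault} if some open state marker based in $B_0(y,2)$ meets another open marker. For $k\ge1$, it is a \emph{$k$-fault} if $B_k(y,200)$ contains
\begin{itemize}
\item two distinct points of $S_k$ which are congruent modulo $m_{k-1}$, or are at $(k-1)$-distance at most $2N_{k-1}^4$; or
\item an $i$-breakdown with $g(k)\le i<k$.
\end{itemize}
Here an \emph{$i$-breakdown}, $i\ge0$, is a point crowded at level~$i$ by the $i$-faults.

A set is \emph{$(j,k)$-regular} if it contains at most one point of~$S_j$, and no $i$-breakdown with $g(j)\le i<k$. For $g(j)<k$ put
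\[
S_j^{(k)}=S_j\cup\{y\in\Z^2: B_k(y,N_k^3)\text{ is not $(j,k)$-regular}\},
\]
and for $g(j)=k\ge0$ put
\begin{equation}
\label{eq_S}
S_j=\bigcap_t\big(S_{j_t}^{(k)}-tw_k\big).
\end{equation}

These events are local. By induction, membership of~$y$ in $S_j$ with $g(j)<k$, and being an $i$-breakdown with $i<k$, are determined by the sites of $B_k(y,1)$. Hence $\{y\in S_j^{(k)}\}$ is determined in $B_k(y,N_k^3+1)$, being a $k$-fault in $B_k(y,201)$, and $\{y\in S_j\}$ with $g(j)=k$ in $B_k(y,12N_k^3)$. In view of~\eqref{eq_orders}, for each~$y$ the events $\{y\in S_j\}$ and $\{y'\in S_j\}$ are independent for all but at most $e^{\ell_j/10}$ points~$y'$.

\begin{lem}
\label{l_upper}
For all $j\ge1$, $k\ge0$ and $y\ne y'$,
\begin{gather}
\IP[y\in S_j]\le\tfrac14e^{-(1-3\delta)\ell_j},\qquad \IP[y,y'\in S_j]\le e^{-3\ell_j/2},\label{eq_Sbound}\\
\IP[B_k(y,1)\text{ contains a $k$-fault}]\le e^{-\delta\ell_k},\qquad \IP[y\text{ is a $k$-breakdown}]\le e^{-\ell_k^3}.\label{eq_Fbound}
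\end{gather}
\end{lem}
\begin{proof}
Let $\gamma_{-1}=1.6$ and $\gamma_k=\gamma_{k-1}-15/\ell_k$, so that $\gamma_k\ge3/2$ for all~$k$. We prove the second bound in~\eqref{eq_Sbound} with exponent $\gamma_{g(j)}\ell_j$. For $j\le J$ the two probabilities in~\eqref{eq_Sbound} are at most $p^{n_j}$ and $p^{2n_j-1}$, and $p^{n_j}\le e^{-(1-2\delta-o(1))\ell_j}$, as required. Now fix~$k$, and assume the bounds for the orders with $g(j)<k$ and for the levels below~$k$.

\emph{Faults.} For $k=0$ there are at most $Ce^{(1+4\alpha)\ell_0}$ relevant pairs of intersecting markers. Each pair is open with probability at most $p^{2n_*-1}\le Ce^{-(3-\delta)\ell_0/2}$, which suffices. For $k\ge1$, we sum~\eqref{eq_Sbound} over dependent pairs, over independent congruent pairs and over independent close pairs, and add the breakdowns. The result is at most
\[
Ce^{-0.4\ell_k}+Ce^{6\delta\ell_k}m_{k-1}^{-2}+CN_{k-1}^8e^{6\delta\ell_k-\alpha\ell_{k-1}}+Ce^{\ell_k}\sum_{i\ge\max(g(k),0)}e^{-\ell_i^3}\le e^{-\delta\ell_k};
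\]
in the last term we used that $\ell_k\le2\ell_i^2$.

\emph{Breakdowns.} Cover $B_k(y,N^4)$ by $CN^8$ unit balls. A breakdown at~$y$ requires faults in $f+1$ of them whose centres are at least $498$ apart, and these events are independent. Its probability is therefore at most $(CN^8e^{-\delta\ell_k})^{f+1}\le e^{-\ell_k^3}$.

\emph{Orders with $g(j)=k$.} Let $j'$ be the order of a part, and $\gamma=\gamma_{k-1}$. The ball $B_k(y,N^3)$ has at most $e^{2\ell_k}$ points. By the induction hypothesis and~\eqref{eq_orders}, it fails to be $(j',k)$-regular with probability at most $2e^{4\ell_k-\gamma\ell_{j'}}$. Since $\ell_k=o(\ell_{j'})$,
\[
\IP[y\in S_{j'}^{(k)}]\le\tfrac12e^{-(1-3\delta)\ell_{j'}},\qquad \IP[y,y'\in S_{j'}^{(k)}]\le e^{5\ell_k-\gamma\ell_{j'}}.
\]
As $|w_k|_k=5N^3$, the conditions on~$y$ in~\eqref{eq_S} are independent. There are at least two of them, so multiplying gives the first bound in~\eqref{eq_Sbound}. If $|y-y'|_k\le\frac52N^3$, the conditions on the pair $\{y,y'\}$ coming from different parts are still independent, and we get $e^{15\ell_k-\gamma\ell_j}\le e^{-\gamma_k\ell_j}$. Otherwise the conditions on $y$ and on $y'$ coming from part~$0$ are independent, and we get $e^{-2(1-3\delta)\ell_{j_0}}\le e^{-1.6\ell_j}$.
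\end{proof}

\subsection{True sources and holes}
A lattice point~$y$ is a \emph{$0$-hole} if, for some state~$\sigma$, some $M\le4\ell_0m_0$ and some coset of $M\Z^2$, there is no $u\in B_0(y,1/(2R_0))$ in this coset with $u+V_\sigma$ open. For $k\ge1$, it is a \emph{$k$-hole} if $B_k(y,1/(2R_k))$ contains no point of~$T_k$, or $B_k(y,10)$ contains a $(k-1)$-collapse. A \emph{$k$-collapse} is a point crowded at level~$k$ by the $k$-holes. For $j\ge1$, the set $T_j$ consists of the points~$y$ such that
\begin{itemize}
\item[(T1)] $B_i(y,N_i^2)$ contains no $i$-hole, for every $0\le i<j$;
\item[(T2)] $y+V_j$ is open, if $j\le J$; and $y+tw_{g(j)}\in T_{j_t}$ for every part~$t$, if $j>J$.
\end{itemize}
Then $T_{j+1}\subset T_j\subset S_j$. Membership in~$T_j$, not being a hole and not being a collapse are increasing in the set of open sites. By induction, $\{y\in T_j\}$ is determined in $B_{j-1}(y,2N_{j-1}^2)$, and being a $k$-hole in $B_k(y,11)$.

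\begin{lem}
\label{l_lower}
For all $j\ge1$ we have $\IP[y\in T_j]\ge2e^{-(1-\delta)\ell_j}$. Moreover, \eqref{eq_Fbound} holds with holes and collapses in place of faults and breakdowns.
\end{lem}
\begin{proof}
At each level the bound for collapses follows from the one for holes as in Lemma~\ref{l_upper}. At level~$0$, fix a state, a coset and a ball of radius $1/(4R_0)$. The ball contains, in this coset, the bases of at least $e^{0.9\ell_0}$ disjoint markers of this state. Each is open with probability at least $e^{-(3/4+\delta)\ell_0}$. A union bound gives the estimate for $0$-holes.

Now let $k\ge1$, and assume all the bounds with indices below~$k$. Then (T1) for order~$k$ has probability at least $1-C\sum_iN_i^4e^{-\delta\ell_i}\ge\frac12$. By the Harris inequality~\cite{Har}, $\IP[y\in T_k]$ is at least $\frac12p^{n_k}\ge\frac12e^{-(1-3\delta/2)\ell_k}$ if $k\le J$, and at least $\frac12\prod_t2e^{-(1-\delta)\ell_{k_t}}$ otherwise. Both are at least $2e^{-(1-\delta)\ell_k}$.

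Let $B$ be a $(k-1)$-ball of radius $N_{k-1}^2$. The Bonferroni inequality, $T_k\subset S_k$ and~\eqref{eq_Sbound} give
\[
\IP[B\cap T_k\ne\emptyset]\ge2|B|e^{-(1-\delta)\ell_k}-|B|e^{-1.4\ell_k}-|B|^2e^{-2(1-3\delta)\ell_k}\ge|B|e^{-(1-\delta)\ell_k}.
\]
A $k$-ball of radius $1/(4R_k)$ contains at least $\ell_k^{-C}e^{\ell_k}/|B|$ such balls for which these events are independent. It therefore misses~$T_k$ with probability at most $\exp(-\ell_k^{-C}e^{\delta\ell_k})$. The $(k-1)$-collapses contribute at most $Ce^{\ell_k-\ell_{k-1}^3}$. A union bound gives the estimate for $k$-holes.
\end{proof}

\section{Proof of Theorem~\ref{t_main}(a)}
\label{s_a}
Let $X=\Z^2\setminus[A]$ and $S_0=\Z^2$. A point is \emph{safe} at level~$k$ if it is at distance at least~$R^2$ from all $k$-faults. By Lemma~\ref{l_dodge} with $r=R$, if a leap starts at a safe point which is not a $k$-breakdown, then in any group Refuter can choose~$b$ so that the leap avoids the faults and ends at a safe point. He will always do so.

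A position of level~$0$ is \emph{lost} if Prover does not hold it, for this~$X$. A position of level~$k+1$ is \emph{lost} if all positions $(u,\sigma)$ which represent it, with $u\in S_k$ safe, are lost.

\begin{lem}
\label{l_sound}
Let $u\in S_k$ be a point which is not a $k$-fault.
\begin{itemize}
\item[(L1)] The position $(u,\sigma)$ is lost if $\sigma$ is Refuter's and one of its successors is lost, or if $\sigma$ is Prover's and all its successors $(u',\sigma')$ with $u'\in S_k$ are lost.
\item[(L2)] If $B_k(u,3N^2)$ is $(j,k)$-regular and contains no $z\in S_j$ with $z-u\equiv\rho\pmod d$, then $\Ask(j,d,\rho)$ at~$u$ is lost.
\item[(L3)] If $u$ is safe, and $B_k(u,N^4)$ is $(j,k+1)$-regular and contains no $z\in S_j$ with $z-u\equiv\rho\pmod M$, then $\Chk(j,M,\rho)$ at~$u$ is lost.
\end{itemize}
\end{lem}

Property (L1) permits backward induction. With Prover confined to~$S_k$, a position is lost if Refuter can reach a lost position in boundedly many moves while avoiding faults. In particular, a challenge leads to a lost position in either of the following cases.
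\begin{itemize}
\item[(C1)] For some unknown, every audit is lost. Refuter takes option~(i).
\item[(C2)] The unknowns can be given values for which the statement is false, and for which every audit of an incorrect residue is lost. Refuter takes option~(ii), and always selects a cell on which Prover's claim differs from the computation for these values.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{l_sound}]
\emph{Step 1: (L1) and (L2) at level~$0$.} Property (L2) holds because $X$ is open. For moves other than steps, (L1) is immediate. Suppose that a step leads to $(u',\sigma')$ with $u'+V_{\sigma'}\subset X$. As $u$ is not a fault, this marker meets no other open marker. Its sites are supported by~$X$, so it is itself justified, and $(u',\sigma')$ is not lost. This proves (L1).

\emph{Step 2: (L1) and (L2) imply (L3) at the same level.} Suppose first that $g(j)<k$. By (L2), an audit is lost unless it concerns the residue of a point of $S_j\cap B_k(u,N^4)$. There is at most one such point, so (C1) or (C2) applies.

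Let now $g(j)=k$. There is no $k$-breakdown in $B_k(u,N^4)$, so the token stays safe between the leaps of an audit. Call part~$t$ \emph{good} if $W_t=B_k(u+tw_k,N^3/2)$ is $(j_t,k)$-regular. If it is not good, then $W_t\subset S_{j_t}^{(k)}$. Some part is good, since otherwise $B_k(u,N^3/2)\subset S_j$, contrary to regularity. By (L2), an audit in which Refuter chooses a good part~$t$ is lost, unless the named residue is that of $z_t-u$, where $z_t+tw_k$ is the only point of $S_{j_t}\cap W_t$.

If $z_t$ does not exist for some good part, (C1) applies. If two of the points~$z_t$ differ, they differ modulo some $d\le4\ell_k$. Refuter asks for the residue modulo~$d$, and chooses a good part which disagrees with the answer. In the remaining case all the $z_t$ equal one point $z\in B_k(u,N^3/2)$, and $z\in S_j$ by~\eqref{eq_S}. By assumption $z-u\not\equiv\rho$, so (C2) applies.

\emph{Step 3: coloured unknowns.} Properties (L1) and (L3) at level~$k$ imply the following.
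\begin{itemize}
\item[($\star$)] Let $y$ not be a $(k+1)$-fault, and let an assertion be made at a safe point $u\in S_k\cap B_{k+1}(y,20)$. Interpret each unknown as the point of $S_{k+1}\cap B_{k+1}(y,200)$ which has its colour; there is at most one. If there is none, or if the assertion is false, then the position is lost.
\end{itemize}
Indeed, the search of an audit stays in $B_{k+1}(y,130)$, where there is no $k$-breakdown. It ends at a safe point~$u'$, and $B_k(u',N^4)$ is $(k+1,k+1)$-regular because $y$ is not a fault. By (L3), the audit is lost unless the named residue is that of a point of $S_{k+1}\cap B_{k+1}(y,200)$. Such a point has the given colour. Hence (C1) or (C2) applies.

\emph{Step 4: (L1) and (L2) at level $k+1$.} Let $z\in S_{k+1}$ not be a $(k+1)$-fault, and let $(u,\sigma)$ represent $(z,\tau)$, with $u\in S_k$ safe. By ($\star$) with $y=z$, we may assume that all of Prover's assertions in the simulation are true.

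In case (S1), Refuter chooses the lost successor. Consider case (S3). A trip is finite, since each leap advances by at least $N/5$ in a fixed direction, while the token stays in a bounded region. A leap cannot pass from one row to another, so the number~$I$ in the central assertion is the correct one. This assertion thus describes an allowed move to some $(z',\tau')$ with $z'\in S_{k+1}$. Likewise the second trip stays at column~$I'$ of~$z'$, and ends near the $I'$-th home. We reach a representation of $(z',\tau')$ at a safe point of~$S_k$, and this is lost by assumption. So (L1) holds.

For (L2), consider case (S2). The search stays in $B_{k+1}(z,2N_{k+1}^2)$, which contains no $k$-breakdown, as $g(j)\le k$. It ends at a safe point~$u'$ with $B_k(u',N^4)\subset B_{k+1}(z,3N_{k+1}^2)$, and (L3) at level~$k$ applies.
\end{proof}

Call $y\in\Z^2$ \emph{$k$-clean} if $B_k(y,N_k^3)$ contains no $k$-fault, and \emph{clean} if it is $k$-clean for all $k\ge0$.

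\begin{lem}
\label{l_clean}
Almost surely, the position $(y,\Start)$ of level~$0$ is lost for every clean~$y$.
\end{lem}
\begin{proof}
Fix~$y$. By~\eqref{eq_Sbound}, the probability that some $z\in S_{K+1}\cap B_{K+1}(y,11)$ has a $(K+1)$-coordinate of $z-y$ of absolute value at most $2Q_K^{-1/2}$ is at most $Ce^{3\delta\ell_{K+1}}Q_K^{-1/2}$. This tends to~$0$ as $K\to\infty$. So almost surely there is a~$K$ with no such~$z$.

Assume that $y$ is clean. We show by downward induction on $k\le K$ that $(u,\Start)$ is lost at level~$k$ for all $u\in S_k\cap B_k(y,3N_k^2)$. Such points are safe. For $k=K$ the ticket~\eqref{eq_ticket} cannot be true, and ($\star$) applies. For $k<K$, Refuter accepts the ticket. The subsequent leaps stay in $B_{k+1}(y,2N_{k+1}^2)$, which contains no $(k+1)$-fault and hence no $k$-breakdown. By ($\star$), either the position is lost at the next assertion, or we reach a representation of $(z,\Start)$ at a safe point, with $z\in S_{k+1}\cap B_{k+1}(y,3N_{k+1}^2)$. The latter is lost by the induction hypothesis.
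\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}(a)]
Suppose that $X\ne\emptyset$. Applying (J2) repeatedly, we find points $y_1,y_2,\dots$ such that $y_i+V_{\Start}\subset X$ and both $0$-coordinates of $y_{i+1}-y_i$ lie in $[\frac12,N_0^2+1]$. We claim that one of them is clean.

By~\eqref{eq_Fbound} and the Borel--Cantelli lemma, almost surely, for every~$y$ and all large~$k$, the ball $B_k(y,N_k^4)$ contains no $k$-fault. Hence, for some~$K$, an initial piece of our sequence has $K$-diameter at least~$1$ and consists of points which are $k$-clean for all $k\ge K$.

Suppose that a piece of the sequence has $(k+1)$-diameter at least~$1$ and consists of $(k+1)$-clean points. Its first point~$y$ is not a $k$-breakdown. So the $k$-distances from~$y$ of the points of $B_k(y,N^4/2)$ which are not $k$-clean are covered by $f$ intervals of length~$3N^3$. Consequently this ball contains an annulus of width~$N^3$, centred at~$y$, consisting of $k$-clean points. The piece has $k$-diameter at least~$Q$ and jumps of size at most $N^2+1$. It therefore crosses the annulus, and contains a piece of $k$-diameter at least~$1$ consisting of $k$-clean points. Descending from~$K$ to~$0$ proves the claim.

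Let $y_i$ be clean. The marker $y_i+V_{\Start}$ meets no other open marker, so it is justified, and Prover holds $(y_i,\Start)$. By Lemma~\ref{l_clean}, this has probability zero.
\end{proof}

\section{Proof of Theorem~\ref{t_main}(b)}
\label{s_b}
Fix $n$, and let $K\ge1$ be minimal with $\Lambda_n\subset B_{K-1}(0,1)$. Then $\ell_K\le\max(\ell_1,3\ln n)$, so Lemma~\ref{l_lower} gives
\[
\IP[0\in T_K]\ge e^{-\ell_K}\ge e^{-\ell_1}n^{-3}.
\]
Assume that $0\in T_K$, and make all sites outside $\Lambda_n$ open; this preserves the event. From now on all notions refer to the modified configuration. By~(O), it is enough to find an open set $X\ni0$ which supports each of its elements.

\subsection{The skeletons}
When all sites are open there are no holes, and $T_j=\Z^2$ for all~$j$. By locality, for $k\ge K$ the set $T_k$ contains all lattice points outside $B_{k-1}(0,3N_{k-1}^2)$, and all $(k-1)$-holes lie in $B_{k-1}(0,12)$. Hence there are no $k$-holes for $k\ge K$. Let $T_0$ be the set of bases of open $\Start$ markers.

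We define a set $\Sigma_k$ of line segments for each $k\ge1$. At level~$k$, a lattice point is
\begin{itemize}
\item \emph{central} if it is within distance $10N$ of $\Sigma_{k+1}$ and at distance at least~$R^2$ from the $k$-holes;
\item \emph{admissible} if it is within distance $20N$ of $\Sigma_{k+1}$ and at distance at least~$R$ from the $k$-holes.
\end{itemize}
A \emph{forward path} is a sequence of lattice points which are not $k$-holes, which lie in~$T_k$ except possibly for the first one, and whose increments have both coordinates in $[3,6]$. Let $D_k$ be the set of points of~$T_k$ from which a forward path of at least~$1$ and at most $100N$ steps leads to a central point. For $z\in D_k$ fix a shortest such path, and call its second point~$z^+$.

For $k\ge1$, rows and columns of points of~$D_k$ are those used in the simulation of level~$k$ by level $k-1$. The \emph{skeleton of $z\in D_k$} consists of the following segments. Each row of~$z$ is taken from the point whose first $k$-coordinate relative to~$z$ is $-7$, up to its crossing with column~$0$ of~$z^+$. Symmetrically, each column is taken from second coordinate~$-7$ up to its crossing with row~$0$ of~$z^+$. These crossings have relative coordinate in $[2.9,6.1]$. Let $\Sigma_k$ be the union of the skeletons of the points of~$D_k$.

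To start this downward recursion, declare all lattice points central at the levels $k\ge K$, so that $D_k=T_k$ there. This agrees with the definition above: for any lattice point~$u$, one of $u\pm e_{k+1}$ belongs to $T_{k+1}$, and $u$ lies on its skeleton.

\begin{lem}
\label{l_skeleton}
For every $k\ge0$ the following holds.
\begin{itemize}
\item[(i)] There is no $k$-collapse within $(k+1)$-distance~$1$ of $\Sigma_{k+1}$. Each point of $\Sigma_{k+1}$ starts an infinite polygonal line in $\Sigma_{k+1}$, whose segments have directions $e_{k+1}$ or $e_{k+1}'$ and $(k+1)$-lengths at most~$14$. One of the first $100N_{k+1}+1$ segments passes through a point of $T_{k+1}$ which is central at level $k+1$.
\item[(ii)] From every admissible point of level~$k$, a forward path of $100N$ steps leads to a central point. In particular, the admissible points of~$T_k$ belong to~$D_k$.
\end{itemize}
\end{lem}
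\begin{proof}
We use downward induction. For $z\in D_{k+1}$, either $z^+$ starts a shorter path of the required kind or it is central. So $z^+\in D_{k+1}$, by~(ii) at level $k+1$, or trivially if $k+1\ge K$. From a point of the skeleton of~$z$, follow its segment to the end, turn onto row or column~$0$ of~$z^+$, follow it through~$z^+$ to its end, and so on. This is the required line. The skeleton of~$z$ lies within $(k+1)$-distance~$8$ of~$z$, and $z$ is not a $(k+1)$-hole. This proves~(i).

Let $u$ be admissible, let $y\in\Sigma_{k+1}$ be within distance $20N$ of it, and let $t=100N$. On the line starting at~$y$ choose $y'$ such that the coordinates of $y'-y$ add up to~$9t$. Then $(y'-y)/t$ lies between $(5,4)$ and $(4,5)$, so $v=(y'-u)/t$ has coordinates in $[3.8,5.2]$. Apply Lemma~\ref{l_dodge} to the $k$-holes with $r=1$, and fix a non-exceptional~$b$. We build a $b$-path step by step. The lattice point nearest to $u_i+v_b$ is a possible next point, so it is not a hole, and some point of~$T_k$ within distance $1/(2R)$ of it can serve as~$u_{i+1}$. We obtain a forward path. It ends within distance~$N$ of~$y'$ and at distance at least~$R^2$ from the holes, that is, at a central point.
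\end{proof}

\subsection{Prover's strategy}
Let the game of level~$0$ begin at $(u,\Start)$, with $u\in T_0$ central. Prover keeps in mind a finite stack of plays, of levels $0,1,\dots$, each simulating the next. When a play reaches~(S3), she finds the move to be simulated by applying her strategy one level higher. A bit chosen by Refuter in~(S1) is entered as his move one level higher. A new play is added when a simulation begins, and the plays above level~$k$ are discarded when the simulation at level~$k$ is abandoned. Since the stack is always finite, it suffices to describe her strategy at one level~$k$. She maintains the following.
\begin{itemize}
\item[(P1)] The token is at a central point between leaps and at admissible points during them. For $k\ge1$ these points lie in~$T_k$, hence in~$D_k$. For $k=0$, each step leads to a position whose marker is open.
\item[(P2)] Her assertions are true. Each coloured unknown stands for a point of $D_{k+1}$ whose skeleton is within distance $10N$ of the token.
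\item[(P3)] If $\Ask(j,d,\rho)$ is reached at~$u$, there is $y\in T_j\cap\Sigma_{k+1}$ with $|y-u|_k\le N$ and $y-u\equiv\rho\pmod d$.
\end{itemize}

\emph{Leaps.} A central point is not a $k$-collapse. By Lemma~\ref{l_dodge} with $r=R$, she can choose a group which contains no exceptional~$b$. She then finds the points of the $b$-path in~$T_k$, as in the last proof. At level~$0$ she announces the displacement $0$ modulo~$M$, and the definition of $0$-holes provides a point at which the marker of the next state is open. So (P1) is preserved as long as her leaps end within distance $10N$ of $\Sigma_{k+1}$.

A leap lands within distance $o(N)$ of the point at which it is aimed. To follow a segment of length $l\ge N$, she divides it into the least number of equal pieces of length at most $0.9N$, and aims at their endpoints in turn. A nearer point is reached by two leaps. She can thus go straight to a nearby point of $\Sigma_{k+1}$, follow any polygonal line in $\Sigma_{k+1}$ using at most $2l/N+2$ leaps for a segment of length~$l$, and stop within distance $o(N)$ of its end.

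\emph{Start.} The token is within distance $10N$ of the skeleton of some $z\in D_{k+1}$, and the ticket is true for this~$z$. She follows the line of Lemma~\ref{l_skeleton}(i) to a central point of $T_{k+1}$. This takes $O(N_{k+1}Q/N)$ leaps, which is within the budget. There she starts a play of level $k+1$.

\emph{Case (S3).} Let her move one level higher be from~$z$ to~$z'$. By (P1) both points lie in $D_{k+1}$, and $|z'-z|_{k+1}\le2$. So the required row of~$z$ and column of~$z'$ cross at a point of both skeletons. She travels to this crossing, and then to the required home of~$z'$. In each trip she makes no leap if the destination is within distance~$N$. Otherwise she follows the straight segment to it, naming its dominant signed coordinate. She stays within distance $2N$ of the row or column, and all her assertions are true.

\emph{Challenges.} She answers according to the true computation and the true residues. In the audit of a coloured unknown~$z$, she walks to~$z$ along its skeleton. This route has a bounded number of segments and length at most $40Q$, so it is within the budget. She enters $\Chk$ within distance $o(N)$ of $z\in D_{k+1}\subset T_{k+1}$.

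\emph{Case (S2).} By (P3) at level $k+1$, the upper token~$z$ is within $(k+1)$-distance $N_{k+1}$ of a point $y\in T_j\cap\Sigma_{k+2}$ with the required residue, where $j>k+1$. By (T1), all points of $B_{k+1}(y,2N_{k+1})$ are central, and in particular are not holes. Also $y\in T_{k+1}$. Hence $z$ is joined to~$y$ by $O(N_{k+1})$ points of $D_{k+1}$, consecutive ones being at $(k+1)$-distance at most~$2$. She walks to~$y$ along their skeletons in $O(N_{k+1}Q/N)$ leaps.

\emph{Check.} In both of the preceding cases she arrives within distance $o(N)$ of a point $y\in T_j\cap D_{k+1}$ for which the statement is true, and she answers accordingly. If $g(j)<k$, then (P3) holds with this~$y$. If $g(j)=k$ and Refuter chooses part~$t$, she aims her leaps at equally spaced points between $y$ and $y+tw_k$. These lie on row~$0$ of the skeleton of~$y$, because $w_k$ is parallel to~$e_{k+1}$. By (T2), property (P3) holds with the point $y+tw_k\in T_{j_t}$.

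Thus (P1)--(P3) are maintained, and Prover always has a move in her states.

\begin{proof}[Proof of Theorem~\ref{t_main}(b)]
Let $X$ be the union of the following markers:
\begin{itemize}
\item the $\Start$ markers based at the central points of~$T_0$;
\item the markers of all positions of level~$0$ which can be reached by a step, in a play which starts from one of these and follows the above strategy;
\item the source markers $y+V_j$ with $j\le J$ and $y\in T_j\cap\Sigma_1$.
\end{itemize}
They are all open and based at admissible points, by (P1), (T1) and (T2). They satisfy (J2), by Lemma~\ref{l_skeleton}(ii) for $k=0$. The state markers satisfy (J3): if Prover continues with her strategy, then either the play goes on for ever without a step, or its next step leads to a marker in our list, or it reaches a question which by (P3) is answered by a source marker in our list. So $X$ is open and supports each of its elements.

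Finally, $0\in T_K=D_K\subset\Sigma_K$. If $0\in\Sigma_{k+1}$ and $1\le k<K$, then $0$ is central at level~$k$ by (T1). It also lies in~$T_k$, hence in $D_k\subset\Sigma_k$. So $0\in T_1\cap\Sigma_1$, and $0\in V_1\subset X$. By~(O), $0\notin[A\cap\Lambda_n]$ whenever $0\in T_K$. This proves~(b), with $c=e^{-\ell_1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman, D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} \textbf{108} (1987), 489--526.
\bibitem{BBPS} P.~Balister, B.~Bollob\'as, M.~Przykucki, P.~Smith. Subcritical $\mathcal U$-bootstrap percolation models have non-trivial phase transitions. \emph{Trans. Amer. Math. Soc.} \textbf{368} (2016), 7385--7411.
\bibitem{BSU} B.~Bollob\'as, P.~Smith, A.~Uzzell. Monotone cellular automata in a random environment. \emph{Combin. Probab. Comput.} \textbf{24} (2015), 687--722.
\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto, C.~Toninelli. Kinetically constrained spin models. \emph{Probab. Theory Related Fields} \textbf{140} (2008), 459--504.
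\bibitem{CLR} J.~Chalupa, P.~L.~Leath, G.~R.~Reich. Bootstrap percolation on a Bethe lattice. \emph{J. Phys. C} \textbf{12} (1979), L31--L35.
\bibitem{CKS} A.~K.~Chandra, D.~C.~Kozen, L.~J.~Stockmeyer. Alternation. \emph{J. ACM} \textbf{28} (1981), 114--133.
\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} \textbf{189} (2019), 75--99.
\bibitem{DRS} B.~Durand, A.~Romashchenko, A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} \textbf{78} (2012), 731--764.
\bibitem{Gacs} P.~G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} \textbf{103} (2001), 45--267.
\bibitem{Har} T.~E.~Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.} \textbf{56} (1960), 13--20.
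\bibitem{H21} I.~Hartarsky. $\mathcal U$-bootstrap percolation: critical probability, exponential decay and applications. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{57} (2021), 1255--1280.
\bibitem{H22} I.~Hartarsky. Bootstrap percolation, probabilistic cellular automata and sharpness. \emph{J. Stat. Phys.} \textbf{187} (2022), article~21.
\bibitem{Men} M.~V.~Menshikov. Coincidence of critical points in percolation problems. \emph{Soviet Math. Dokl.} \textbf{33} (1986), 856--859.
\bibitem{Nair} M.~Nair. On Chebyshev-type inequalities for primes. \emph{Amer. Math. Monthly} \textbf{89} (1982), 126--129.
\bibitem{Sch} R.~H.~Schonmann. On the behavior of some cellular automata related to bootstrap percolation. \emph{Ann. Probab.} \textbf{20} (1992), 174--193.
\bibitem{TB} C.~Toninelli, G.~Biroli. A new class of cellular automata with a discontinuous glass transition. \emph{J. Stat. Phys.} \textbf{130} (2008), 83--112.
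\end{thebibliography}

\end{document}
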